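\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\cO}{{\cal O}}
\newcommand{\cE}{{\cal E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\large\bf The Horowitz-Myers inequality in ten dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}

\noindent Horowitz and Myers conjectured that the product of the AdS soliton with a five-sphere has the least energy among solutions of type IIB supergravity with its asymptotics. Brendle and Hung proved the reduction of this conjecture to Riemannian four-manifolds. Under their topological hypothesis, we prove the ten-dimensional inequality for maximal initial data. We assume no symmetry and no product structure, and all the bosonic fields may be present. We first prove a Penrose inequality with five-form flux, and apply it to two-ended minimal hypersurfaces to show that the energy is bounded below. We then identify the infimum by creasing the boundary of a region and filling the creases with warped wedges.

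\section{Introduction}

\noindent When infinity contains a circle that is contractible in the interior, positive energy theorems can fail. The AdS soliton is the standard example. In type IIB supergravity, its time-symmetric slice is the nine-manifold ${\mathbb R}^2\times T^2\times S^5$ with metric
\begin{equation}
\frac{ds^2}{1-ce^{-4s}}+e^{2s}\left[(1-ce^{-4s})\,d\theta^2+g_{T^2}\right]+g_{S^5}\ ,\qquad c=(\pi/\beta)^4\ . \label{soliton}
\end{equation}
Here $\theta$ has period $\beta$, the torus $T^2$ is flat, and $S^5$ is the unit sphere, which carries five-form flux. The mass is negative. Horowitz and Myers \cite{HM} identified it with the Casimir energy of a gauge theory, and argued that if the AdS/CFT correspondence holds without supersymmetry then no solution has less energy.

They gave three versions of their conjecture. Conjecture 1, which is what the correspondence predicts, concerns all solutions of the ten-dimensional theory. Conjecture 2 is the five-dimensional statement that remains if one assumes that neither deforming the sphere nor exciting the other fields can lower the energy. Conjecture 3 is its time-symmetric case, a statement about four-manifolds of scalar curvature $-12$.

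Most later work concerns the reduced versions. There is perturbative evidence \cite{HM,CM}, a static uniqueness theorem \cite{GSW}, and a proof for symmetric metrics \cite{BCHMN}. Balehowsky and Woolgar \cite{BW} deduced from Conjecture 3 that the mass of the soliton must increase under normalized Ricci flow, and then verified that it does. Conjecture 3 was proved by Brendle and Hung \cite{BH1,BH2}, in dimensions up to seven, assuming that the projection onto the flat directions extends over the manifold. In ten dimensions, solutions depending only on the radius were studied in \cite{KP}.

The proof in \cite{BH1} descends through minimal hypersurfaces to a surface and then uses the Gauss-Bonnet theorem. In ten dimensions the descent stops at a seven-manifold, since the sphere cannot be sliced away. Moreover, there is no cosmological constant. Its role is played by the flux, whose density can be small on large regions. We therefore use a different argument.

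Let $T^3=S^1_\beta\times T^2$, with flat metric $g_T$ and linear coordinates $y$. On $[s_0,\infty)\times T^3\times S^5$ put $b=ds^2+e^{2s}g_T+g_{S^5}$, and let $F_0$ be the volume form of $S^5$. A tensor is $\cO(e^{-\gamma s})$ if its components, and all their coordinate derivatives, are bounded by multiples of $e^{-\gamma s}$. Components are taken in the frame formed by $\partial_s$, the $e^{-s}\partial_y$ and a local frame on $S^5$. The mass of $g=b+h$ is
\begin{equation}
m[g]=\lim_{s\to\infty}e^{4s}\int_{T^3\times S^5}\left[3h_{ss}+\tr_Sh-\partial_s(\tr_Th+\tr_Sh)\right]\ , \label{mass}
\end{equation}
where $\tr_T$ and $\tr_S$ are the $b$-traces over the torus and the sphere. This is the Chru\'sciel-Herzlich integral \cite{CH} for the lapse $e^s$. For (\ref{soliton}) it equals $-(\pi/\beta)^4\,{\rm vol}(T^3\times S^5)$.

\bigskip
\noindent{\bf Theorem 1.1.} {\sl Let $(N,g)$ be a complete, connected, oriented nine-manifold with a five-form $F$. Suppose that the complement of a compact set is an end as above, and that for some $\kappa>2$
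$$g-b,\ F-F_0\in\cO(e^{-\kappa s})\ ,\qquad R-8|F|^2\in\cO(e^{-(\kappa+2)s})\ .$$
Suppose that the projection of the end onto $T^2$ extends continuously to $N$. If
\begin{equation}
R\ge 8|F|^2+4\|dF\| \label{energy}
\end{equation}
everywhere, then}
\begin{equation}
m[g]\ge-\left(\frac{\pi}{\beta}\right)^4{\rm vol}(T^3\times S^5)\ . \label{main}
\end{equation}

\noindent Here $R$ is the scalar curvature. The norm $\|\cdot\|$ is the comass, the largest value of a form on an orthonormal set of vectors.

\bigskip
\noindent{\bf Corollary 1.2.} {\sl A maximal initial data set for type IIB supergravity, with the asymptotics and topology of Theorem 1.1, has mass at least that of the AdS soliton.}

\bigskip
\noindent{\bf Proof.} Let $\Phi$ be the dilaton, and let $H_3$, $F_3$, $F_5$ be the pullbacks of the field strengths to the slice. By self-duality, the electric and magnetic parts of the five-form have equal norms. On a maximal slice the Hamiltonian constraint therefore gives
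$$R\ge\tfrac12|F_5|^2+\tfrac12e^{-\Phi}|H_3|^2+\tfrac12e^{\Phi}|F_3|^2\ge\tfrac12|F_5|^2+|H_3|\,|F_3|\ .$$
The Bianchi identity $dF_5=H_3\wedge F_3$ gives $\|dF_5\|\le|H_3|\,|F_3|$. Hence $F=F_5/4$ obeys (\ref{energy}). \qed
\bigskip

This is the inequality of Conjecture 1 for maximal data. We do not treat non-maximal slices, the case of equality, or deformations of the sphere with the borderline decay $\kappa=2$.

The proof runs as follows. After slicing away $T^2$, we cut the remaining seven-manifold in half along a two-ended minimal hypersurface. We then study all mean-convex regions $W$ which meet infinity in an interval, of length $\ell$ say. Let $a$ be the area of the neck of the boundary hypersurface. There are three operations on $W$.
\begin{itemize}
\item Pushing the boundary inward removes mass at least $3a^{4/3}$ per unit length. This is a Penrose inequality.
\item Creasing the boundary through a total angle $\sigma$ adds mass at most $2\sigma a$.
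\item Filling the creases with wedges multiplies both length and mass by $e^{\sigma/\pi}$.
\end{itemize}
The first operation and a crude form of the second show that $\ell^3m(W)$ is bounded below. The three together determine the infimum.

We use the minimal slicing of Schoen and Yau \cite{SY}, and the warping of a stable hypersurface by a Jacobi field as in Gromov and Lawson \cite{GL}. The main external results are the Penrose inequality of Bray and Lee \cite{BL} and the generic regularity theorem of Chodosh, Mantoulidis, Schulze and Wang \cite{CMS,CMSW}.

Section 2 defines the weighted manifolds and their masses. Section 3 proves the Penrose inequality with flux. Section 4 constructs families of minimal hypersurfaces, and section 5 uses them to crease and stretch. Theorem 1.1 is proved in section 6, and section 7 interprets the constant. An appendix deals with singular minimizers.

All fields are smooth. Forms are normed so that $|F_0|=1$. The mean curvature of a boundary refers to the outward normal, and is positive for a Euclidean ball. We write $O(\cdot)$ for ordinary bounds without derivatives. From now on, areas and fluxes are divided by ${\rm vol}(S^5)=\pi^3$.

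\section{Weighted manifolds and mass}

\noindent Decreasing $\kappa$ if necessary, we fix $2<\kappa<3$.

\bigskip
\noindent{\bf Definition 2.1.} A {\it data set of level} $k\in\{0,1,2,3\}$ is a complete oriented manifold $(M,g)$ of dimension $9-k$, with a weight $\rho>0$, a five-form $F$ and a smooth function $P\ge\|dF\|$, such that
\begin{equation}
\cE:=R_\rho-8|F|^2-4P\ge0\ ,\quad R_\rho:=R-2\Delta\log\rho-\left(1+\tfrac1k\right)|\nabla\log\rho|^2\ . \label{E}
\end{equation}
For $k=0$ we take $\rho=1$ and $R_\rho=R$. Outside a compact set, $M$ consists of finitely many ends $[s_0,\infty)\times T^{3-k}\times S^5$. On these, with $b=ds^2+e^{2s}g_T+g_{S^5}$, $h:=g-b$ and $w:=\log\rho-ks$, we require
\begin{equation}
h,\ w,\ F-F_0\in\cO(e^{-\kappa s})\ ,\qquad P,\ \cE\in\cO(e^{-(\kappa+2)s})\ . \label{decay}
\end{equation}
The data are {\it strict} if $\cE>0$ and $e^{(\kappa+2)s}\cE$ is bounded away from zero on the ends.
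\bigskip

The manifold of Theorem 1.1 is a data set of level $0$, with $4P=R-8|F|^2$.

The quantity $R_\rho$ is the scalar curvature of $g+\rho^{2/k}g_{T^k}$ on $M\times T^k$. For a hypersurface $\Sigma\subset M$, we write $H$ and $K$ for the mean curvature and second fundamental form of $\Sigma\times T^k$. Accordingly, {\it area}, {\it minimal} and {\it mean-convex} refer to the weight $\rho$. For a foliation with unit normal $\nu$ and lapse $u$, the Gauss and Riccati equations give
\begin{equation}
R_\rho=R^\Sigma_\rho-2u^{-1}\Delta_\rho u-2\nu(H)-H^2-|K|^2\ , \label{gauss}
\end{equation}
where $\Delta_\rho u=\rho^{-1}\dv_\Sigma(\rho\nabla u)$.

Suppose that $\Sigma$ is minimal and has a Jacobi field $A>0$. Give $\Sigma$ the weight $\rho A$, the level $k+1$, and the restrictions of $g$, $F$ and $P$. By (\ref{gauss}), the quantity (\ref{E}) for these {\it induced data} is
\begin{equation}
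\cE+|K|^2+8\left(|F|^2-|F_\Sigma|^2\right)+\frac{|\nabla^\Sigma\log(\rho/A^k)|^2}{k(k+1)}\ \ge\ 0\ , \label{descent}
\end{equation}
where the last term is omitted if $k=0$.

It is useful to express the mass without derivatives. On an end put
$$p:=\tfrac12(\tr_Th+\tr_Sh)+w+\tfrac12\int_s^\infty(3h_{ss}+\tr_Sh)\,ds\ .$$
Let $y$ be a unit linear coordinate on the torus whose level sets are subtori. We call the hypersurfaces $y=const$ {\it planes}, and write $H_0$ for their mean curvature in the direction of increasing $y$. A bar denotes the average at fixed $s$ and $y$, and a prime on such an average denotes $\partial_s$. Then
\begin{equation}
\bar p''+4\bar p'+e^{-s}\partial_y\bar H_0\in\cO(e^{-(\kappa+2)s})\ . \label{plane}
\end{equation}
For $k=3$ there is no $y$, and the term in $H_0$ is omitted.

To check this, apply (\ref{gauss}) to the planes. Quadratic terms are $\cO(e^{-2\kappa s})$, and $2\kappa>\kappa+2$. Let $n$, $a_1$, $a_2$ be the averages of $\frac12h_{ss}$, $\frac12\tr_Th+w$, $\frac12\tr_Sh$. The linear part of $R_\rho+2\nu(H_0)$ averages to
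$$6n'+24n-2a_1''-8a_1'-2a_2''-6a_2'-8a_2\ .$$
By Stokes' theorem, the flux of $F$ through each sphere is $1+\cO(e^{-(\kappa+2)s})$. Up to this error, the linear part of $-8|F|^2$ therefore averages to $16a_2$. The sum is $-2(\bar p''+4\bar p')$, and (\ref{plane}) follows from (\ref{decay}).

A graph $y=t+\varphi$ with $\varphi\in\cO(e^{-(\kappa+1)s})$ has mean curvature
\begin{equation}
H=H_0|_{y=t}-e^s\Delta_0\varphi+\cO(e^{-2\kappa s})\ ,\quad \Delta_0:=\partial_s^2+4\partial_s+\Delta_{S^5}+e^{-2s}\Delta_{T'}\ , \label{graph}
\end{equation}
where $T'$ is the subtorus $y=t$.

We shall use two elementary facts. First, $e^{-\gamma s}$ is a strict supersolution of $\Delta_0$ for $0<\gamma<4$. Second, a function $q(s)\to0$ with $q''+4q'\in\cO(e^{-(\kappa+2)s})$ is a multiple of $e^{-4s}$ up to $\cO(e^{-(\kappa+2)s})$.

Averaging (\ref{plane}) over $y$, we see that each end has a finite {\it mass density}
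\begin{equation}
\mu:=8\lim_{s\to\infty} e^{4s}\langle p\rangle=\lim_{s\to\infty} e^{4s}\left\langle3h_{ss}+\tr_Sh-\partial_s(\tr_Th+\tr_Sh+2w)\right\rangle\ , \label{mu}
\end{equation}
where $\langle\cdot\rangle$ is the average at fixed $s$. Theorem 1.1 asserts that $\mu\ge-(\pi/\beta)^4$.

\bigskip
\noindent{\bf Definition 2.2.} A {\it domain} $W$ of {\it width} $\ell$ is defined like a data set of level $2$, except that it has a boundary and its ends are slabs
$$\varphi_-\le y\le\ell+\varphi_+\ ,\qquad\varphi_\pm\in\cO(e^{-(\kappa+1)s})\ ,$$
over $[s_0,\infty)\times S^5$. The boundary consists of smooth faces, which meet in pairs along disjoint closed edges at interior angles in $(0,\pi)$. The faces have $H\ge0$, with $H>0$ near the edges and $H=0$ outside a compact set. The {\it mass} $m(W)$ is the sum over the ends of
\begin{equation}
8\lim_{s\to\infty}e^{4s}\left(\int_0^\ell\bar p\,dy+\bar\varphi_+-\bar\varphi_-\right)\ . \label{mW}
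\end{equation}

We extend the fields beyond the faces, keeping the decay of $h$, $w$ and $F-F_0$. The limit (\ref{mW}) exists because the terms in $H_0$ from (\ref{plane}) and (\ref{graph}) cancel. A substitution $y\mapsto y+\varphi$, with $\varphi\in\cO(e^{-(\kappa+1)s})$ depending on all the coordinates, preserves (\ref{decay}). It adds $\partial_y\varphi+\cO(e^{-2\kappa s})$ to $p$, and so leaves $m(W)$ unchanged.

A possibly empty union $Z$ of edges {\it splits} $W$ if $\partial W=\partial_-W\cup\partial_+W$, where $\partial_\pm W$ are unions of faces that meet exactly in $Z$, the lower face of every end lies in $\partial_-W$, and the upper face lies in $\partial_+W$.

\section{A Penrose inequality with flux}

\noindent Consider an asymptotically flat six-manifold with nonnegative scalar curvature, metric decay of order greater than $2$, and scalar curvature decay of order greater than $6$. If it is complete, its ADM mass obeys $m_{\rm ADM}\ge0$ \cite{Schoen}. If instead it has an outer-minimizing minimal boundary of normalized area $\hat a$, then $2m_{\rm ADM}\ge\hat a^{4/5}$ \cite{BL}.

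We reduce the following statement to these two. Products of conformal factors are used in a similar way in the uniqueness theory of dilaton black holes \cite{MS}. For the charged Penrose inequality in three dimensions, see \cite{KWY}.

\bigskip
\noindent{\bf Proposition 3.1.} {\sl Let $\Sigma$ be a connected data set of level $3$ with one or two ends. Let $a$ be the least weighted area of a hypersurface separating the two ends, or $a=0$ if there is one end. Then each end has $\mu\ge3a^{4/3}$.}

\bigskip
\noindent{\bf Proof.} Choose an end. Let $E$ be the vector field dual to $F$, with its sign chosen so that $E=\partial_s+\cO(e^{-\kappa s})$ there. Then $|E|=|F|$ and $|\dv E|\le P$. With $\phi=\rho^{2/3}$ and $V=4|E|^2+2P$, equation (\ref{E}) reads
\begin{equation}
R-3\phi^{-1}\Delta\phi=2V+\cE\ . \label{phi}
\end{equation}

Fix $\lambda>0$ and $c>1$. Choose a smooth function $\eta$ on $[1,\infty)$ with $\eta(1)=0$, with $x-1\le\eta(x)\le x$, and with $\eta(x)=x$ for $x\ge c$. Put $G(x)=(8\int_1^x\eta)^{1/2}$. Then $G$ is smooth and increasing, $GG'=4\eta$, and $2(x-1)\le G\le2x$. For $x\ge c$ we have $G^2=4(x^2-c_0^2)$, with $1\le c_0\le c$. We solve
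\begin{equation}
\Delta\zeta=4\eta(\zeta)|E|^2+G(\zeta)P\ . \label{zeta}
\end{equation}

The ends of $\Sigma$ are cylindrical, $V\ge0$, and $V=4+\cO(e^{-\kappa s})$. Hence $\Delta v=Vv$ has a positive solution which is $e^{2s}(1+\cO(e^{-\kappa s}))$ on the chosen end and tends to zero on the other. The right side of (\ref{zeta}) lies between $V(\zeta-1)$ and $V\zeta$. Thus $\max(1,\lambda v)$ is a subsolution and $1+\lambda v$ is a supersolution, and there is a solution $\zeta$ between them.

On the other end, $\zeta\to1$ in $C^1$. On the chosen end, $\zeta-\lambda v$ is bounded and $(\Delta-V)(\zeta-\lambda v)=P(G-2\zeta)$, so $\zeta-\lambda v\in\cO(e^{-s})$. Therefore
$$\zeta=\lambda e^{2s}(1+z)\ ,\qquad z\in\cO(e^{-\kappa s})\ .$$

Equation (\ref{zeta}) was chosen so that, with $G=G(\zeta)$,
$$\dv\left[G\,(\nabla\zeta-GE)\right]=G'\,|\nabla\zeta-GE|^2+G^2(P-\dv E)\ge0\ .$$
The field in brackets tends to zero on the other end, so its flux through large spheres of the chosen end is nonnegative. There $G=2\lambda e^{2s}(1+\cO(e^{-\kappa s}))$ and $\nabla\zeta-GE\in\cO(e^{(2-\kappa)s})$. Hence the flux of $\nabla\zeta-GE$ is at least $-o(e^{-2s})$. Since $G=2\zeta-c_0^2/\zeta+O(\zeta^{-3})$, this flux equals
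$$\lambda e^{2s}\langle\partial_sz+\tr_Sh-h_{ss}\rangle+c_0^2\lambda^{-1}e^{-2s}+o(e^{-2s})\ .$$
We conclude that
\begin{equation}
e^{4s}\langle\partial_sz\rangle\ge e^{4s}\langle h_{ss}-\tr_Sh\rangle-c^2\lambda^{-2}-o(1)\ . \label{zflux}
\end{equation}

Now let $\hat g=\chi g$, where $\chi=\phi^{3/5}\zeta^{2/5}=(\rho\zeta)^{2/5}$. By (\ref{phi}),
$$\chi\hat R=R-5\chi^{-1}\Delta\chi=\cE+2\left(V-\zeta^{-1}\Delta\zeta\right)+\tfrac65|\nabla\log(\phi/\zeta)|^2\ge0\ .$$
The chosen end is asymptotically flat for $\hat g$, with Euclidean radius $\lambda^{1/5}e^s$. The metric decays with order $\kappa$ and $\hat R$ with order $\kappa+4$. To linear order, the relative metric perturbation is $\hat h=h+\frac25(w+z)b$. The ADM integral is therefore
\begin{align*}
10\,m_{\rm ADM}&=\lambda^{4/5}\lim e^{4s}\langle5\hat h_{ss}-\tr_S\hat h-\partial_s\tr_S\hat h\rangle\\
&=\lambda^{4/5}\lim e^{4s}\langle5h_{ss}-\tr_Sh-\partial_s(\tr_Sh+2w+2z)\rangle\\
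&\le\lambda^{4/5}\left(\mu+2c^2\lambda^{-2}\right)\ ,
\end{align*}
by (\ref{zflux}) and (\ref{mu}).

If there is one end, then $m_{\rm ADM}\ge0$, and we let $\lambda\to\infty$.

If there are two, the large spheres of both ends are mean-convex for $\hat g$, so there is a smooth separating hypersurface of least $\hat g$-area. It is outer-minimizing, and its $\hat g$-area is $\int\rho\zeta\ge a$. Applying \cite{BL} to its exterior and letting $c\to1$ gives $\mu\ge5(a/\lambda)^{4/5}-2\lambda^{-2}$. Take $\lambda=a^{-2/3}$. \qed

\section{Families of minimal hypersurfaces}

\noindent We need three Plateau problems at infinity, each with a parameter $t$.
\begin{itemize}
\item[(A)] $M$ is a one-ended data set of level $0$ or $1$, and a coordinate $y$ of period $L$ extends to a map $M\to{\mathbb R}/L{\mathbb Z}$. In the associated infinite cyclic cover, we prescribe the set $\{y<t\}$ at infinity.
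\item[(B)] $W$ is a one-ended domain. We prescribe $\{|y-\ell/2|<t/2\}$, for $0<t<\ell$.
\item[(C)] $W$ is a domain split by $Z$, with interior angle $\vartheta$ along $Z$. We prescribe $\{y<t\}$ in each end, for $0<t<\ell$, and we prescribe $Z$ as the finite boundary.
\end{itemize}

\noindent{\bf Proposition 4.1.} {\sl In each case, for almost every $t$ there is a smooth two-sided minimal hypersurface $\Sigma_t$ without compact components, called a leaf, with the following properties.

Its ends are graphs of functions in $\cO(e^{-(\kappa+1)s})$ over the planes bounding the prescribed set. Its boundary is a union of components of $Z$ in case (C), and is empty otherwise. Leaves meet each other and $\partial W$ only along $Z$, and there transversally.

Each leaf has a Jacobi field $A_t=e^s(1+\cO(e^{-\kappa s}))$, which is positive in the interior and vanishes on $\partial\Sigma_t$ with slope $\alpha_t>0$. We put $\alpha_t=0$ on the rest of $Z$. The induced data obey (\ref{E}) and (\ref{decay}). If $\mu_t$ is the sum of the mass densities of their ends, then in the three cases
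\begin{align}
&\int_0^L\mu_t\,dt\le L\,\mu(M)\ , \label{A}\\
&\frac12\int_{t_1}^{t_2}\mu_t\,dt\le m(W_{t_2})-m(W_{t_1})\ ,\qquad0<t_1<t_2\le\ell\ , \label{B}\\
&\int_0^\ell\mu_t\,dt\le m(W)\ ,\qquad\int_0^\ell\alpha_t\,dt\le\vartheta\ \mbox{ on }Z\ . \label{C}
\end{align}
In case (B), $\Sigma_t$ exists for every $t$ and cuts off a one-ended domain $W_t\subset W$ of width $t$. We put $W_\ell=W$.}

\bigskip
\noindent{\bf Proof.} {\it Existence.} In $\{s\le S\}$, minimize the area of $\partial\Omega$ among sets $\Omega$ with the prescribed trace on $s=S$. In case (C), minimize the area of the current $\partial\Omega-\partial_-W$ instead. In case (A), use sets that differ from $\{y<t\}$ by finite volume.

By the usual argument with unions and intersections, the largest minimizers increase with $t$. In case (A) they are equivariant. Let $S\to\infty$ along a sequence for which they converge for a countable dense set of $t$, and take monotone limits for the other $t$. This gives an increasing family $\Omega_t$. We let $\Sigma_t$ be the union of those components of the minimizing hypersurface that reach the ends.

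{\it The ends.} Put $x=e^{-s}$. The complement of a half-disc $\{(y-c)^2+x^2<r^2\}$ has $H=2x/r+O(x^\kappa)$, which is positive for $r$ less than some $r_0\le1$. Growing such half-discs from $r=0$ shows that the minimizers avoid them, provided their bases avoid the prescribed planes.

Hence, beyond some $s_0$, the minimizers lie within $O(e^{-2s})$ of those planes in the coordinate $y$. This is a distance $O(e^{-s})$. By De Giorgi's regularity theorem \cite{Giusti} they are graphs there, say $y=t+\varphi_t$. (In case (B), $t$ is replaced by $(\ell\pm t)/2$.) The constants are independent of $S$ and $t$, provided in case (B) that $t$ stays away from $0$. Comparison with a fixed competitor now bounds the area in $\{s\le s_0\}$, so $\Sigma_t\cap\{s\le s_0\}$ is compact, also in case (A).

The minimal surface equation gives $\Delta_0\varphi_t=O(e^{-(\kappa+1)s})$, since the nonlinear terms are $O(e^{-4s})$. The barrier $e^{-(\kappa+1)s}$ and Schauder estimates give the same bound for $\varphi_t$ and its covariant derivatives. A coordinate derivative along $T'$ costs at most a factor $e^s$, so it still tends to zero. It solves the differentiated equation, and the same barrier restores the lost factor. By induction, $\varphi_t\in\cO(e^{-(\kappa+1)s})$.

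{\it Regularity.} In cases (B) and (C), the maximum principle \cite{SW} keeps $\Sigma_t$ away from $\partial W\setminus Z$. The ambient dimension is seven, so $\Sigma_t$ is smooth in the interior.

Near $Z$ the faces are strictly mean-convex, so the minimizer also minimizes locally in an extension of $W$. By Hardt and Simon \cite{HS}, near each point of $Z$ it is either a smooth hypersurface with boundary, or its support continues smoothly across $Z$. The second possibility is excluded because $\vartheta<\pi$. Disjointness and transversality follow from the strong maximum principle and the Hopf lemma.

In case (A), almost every leaf is smooth by Appendix A.

{\it Jacobi fields.} The monotone family $\Omega_t$ is continuous in $L^1_{\rm loc}$ except at countably many $t$. For almost every $t$, the monotone function $t+\varphi_t$ is also differentiable in $t$ at each point of a countable dense subset of the ends. Fix such a $t$, with $\Sigma_t$ smooth.

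Then $\Sigma_{t'}\to\Sigma_t$ smoothly with multiplicity one, up to the boundary. The normal separation divided by $t'-t$ is a positive solution of a linear elliptic equation, and vanishes on $\partial\Sigma_t$. It is bounded at a point of each component. By the interior and boundary Harnack inequalities and Schauder estimates, a subsequence converges to a Jacobi field $A_t\ge0$. In case (B) we multiply it by $2$, so that each end moves at unit speed.

On an end, the difference quotients of $\varphi_t$ tend to zero at infinity and solve the linearized graph equation. The barrier argument applies to them. It shows that $f_t:=1+\partial_t\varphi_t$ obeys $f_t-1\in\cO(e^{-(\kappa+1)s})$, with constants bounded by multiples of
$$\Lambda_t:=1+f_t(x_0)\ ,$$
where $x_0$ is a fixed point. By monotonicity, $\Lambda_t$ is integrable in $t$. We have
$$A_t=e^sf_t\left(1+\tfrac12h_{yy}+\cO(e^{-2\kappa s})\right)\ ,$$
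so $A_t>0$ and $\alpha_t>0$ by the maximum principle. The terms added to $\cE$ in (\ref{descent}) are $\cO(e^{-2\kappa s})$, so the induced data obey (\ref{decay}).

{\it The inequalities.} The function $p$ of the induced data is $p|_{y=t}+f_t-1+\cO(e^{-2\kappa s})$. Put $q_t=\bar p|_{y=t}+\bar f_t-1$. The linearized graph equation reads $\Delta_0f_t=e^{-s}\partial_yH_0+O(\Lambda_te^{-(2\kappa+1)s})$. Together with (\ref{plane}), this gives $q_t''+4q_t'=O(\Lambda_te^{-(\kappa+2)s})$. Hence $8e^{4s}q_t$ converges to the mass density of this end of $\Sigma_t$, with error $O(\Lambda_te^{(2-\kappa)s})$, and we may integrate the limit in $t$.

The integral of the derivative of a monotone function is at most its increment. Therefore
$$\int_{t_1}^{t_2}q_t\,dt\le\int_{t_1}^{t_2}\bar p\,dy+\bar\varphi_{t_2}-\bar\varphi_{t_1}\ .$$
The mass inequalities follow on comparing with (\ref{mu}) and (\ref{mW}). Here we use periodicity in case (A), and otherwise the fact that the leaves lie between the faces.

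Finally, the angle between the minimizer and $\partial_-W$ at a point of $Z$ is monotone in $t$ and lies in $[0,\vartheta]$. Its derivative is $\alpha_t$ when that point lies in $\partial\Sigma_t$. This gives the second part of (\ref{C}). \qed
\bigskip

For a leaf of type (B), let $a_t$ be the least $\rho A_t$-weighted area of a hypersurface of $\Sigma_t$ separating its two ends. The minimum is attained by a smooth hypersurface, the {\it neck}. If $\Sigma_t$ is disconnected, the neck is empty and $a_t=0$. Proposition 3.1 and (\ref{B}) give
\begin{equation}
m(W_{t_2})-m(W_{t_1})\ge3\int_{t_1}^{t_2}a_t^{4/3}\,dt\ . \label{push}
\end{equation}

\section{Collars, creases and stretching}

\noindent Throughout this section, $W$ is a strict one-ended domain of width $\ell$.

\bigskip
\noindent{\bf Lemma 5.1 (Collars).} {\sl Let $\Sigma$ be a leaf of type (B) or (C), with Jacobi field $A$, slope $\alpha$ and total mass density $\mu_\Sigma$. Let $T>0$. For small $\epsilon>0$, one can cut $W$ along $\Sigma$ and insert the collar $\Sigma\times[0,T]$, with metric $g_\Sigma+A^2d\tau^2$ and with $\rho,F,P$ pulled back from $\Sigma$, between two thin transition regions.

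The result is smooth away from $Z$, obeys (\ref{decay}), and is strict. The collar adds $T$ to the width for each end of $\Sigma$, adds $T\mu_\Sigma$ to the mass, and adds $T\alpha$ to the angle at $Z$. Each transition region changes these quantities by $O(\epsilon)$.}

\bigskip
\noindent{\bf Proof.} We first embed $\Sigma$ in a smooth family $\Sigma^\xi$, $|\xi|<\xi_0$, with initial velocity $A$ and fixed boundary. Since $A$ is a Jacobi field, any such family has $H=O(\xi^2)$. We refine it in two places.

On an end, start with the graphs $y=t+\varphi_t\pm\xi f_t$, which have $H=\xi^2\cO(e^{-\kappa s})$. The Dirichlet problem for $\Delta_0$ on a half-cylinder is solvable in $\cO(e^{-(\kappa+1)s})$. By (\ref{graph}), a correction of size $\xi^2\cO(e^{-(\kappa+1)s})$ then improves this to $H=\xi^2\cO(e^{-2\kappa s})$.

Near $\partial\Sigma$, let $r$ be the distance to $Z$. Start with the normal graphs of $\xi A$, and add $\xi^2r^2$ times a smooth function so that $H=0$ along $Z$. Then $H$ is $\xi^2r$ times a smooth function.

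Join these families by a cutoff. For small $\xi_0$ the result is a foliation, which is smooth in polar coordinates about $Z$. Its lapse $u$ is comparable to $A$. Setting $s=0$ on the compact part, we have everywhere
\begin{equation}
|H|/u\le C\xi^2e^{-2\kappa s}\ ,\qquad|\nu(H)|\le C|\xi|e^{-2\kappa s}\ . \label{small}
\end{equation}

Choose a smooth function $\xi(\tau)$ which equals $\tau+\epsilon$ for $\tau\le-2\epsilon$, vanishes on $[0,T]$, and equals $\tau-T-\epsilon$ for $\tau\ge T+2\epsilon$. We can arrange $0\le\dot\xi\le1$ and $|\ddot\xi|\le C/\epsilon$. Let $\Pi$ be the map to $W$ defined by $\tau\mapsto\xi(\tau)$. Pull back $\rho$, $F$ and $P$ by $\Pi$, and put
$$\tilde g=\Pi^*g+(1-\dot\xi^2)\,u^2d\tau^2\ .$$
The slices $\tau=const$ have the same induced data and lapse as the $\Sigma^{\xi(\tau)}$, and their second fundamental form is $\dot\xi K$. By (\ref{gauss}) and (\ref{small}),
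$$\tilde R_\rho=R_\rho+(1-\dot\xi^2)\left(2\nu(H)+H^2+|K|^2\right)-2\ddot\xi H/u\ \ge\ R_\rho-C\epsilon\,e^{-2\kappa s}\ .$$
Since $\Pi$ is $1$-Lipschitz, neither $|F|$ nor $\|dF\|$ increases. So the new data are strict for small $\epsilon$. The change in $\cE$ is $\cO(e^{-2\kappa s})$.

On the ends, change $y$ as in section 2 so that the $\Sigma^\xi$ are planes, and then use $\pm\tau$ in place of $y$. Then (\ref{decay}) holds, and the new $p$ at $\tau$ is the old $p$ at $\xi(\tau)$, up to $\cO(e^{-2\kappa s})$. On these planes $\partial_yH_0\in\cO(e^{-2\kappa s})$. So by (\ref{plane}), $8e^{4s}\bar p$ converges uniformly to a bounded function of $\xi$, whose value at $\xi=0$ is the mass density of that end of $\Sigma$. This proves the claim about the mass.

The angle added at $Z$ is the integral of $(1-\dot\xi)\lim_{r\to0}(u/r)$ over $\tau$, which is $T\alpha+O(\epsilon)$. \qed
\bigskip

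A single wedge has an angle $T\alpha$ that we cannot control. By (\ref{C}), however, a suitable combination of many wedges has controlled angle and controlled mass.

\bigskip
\noindent{\bf Proposition 5.2 (Stretching).} {\sl Suppose that $Z$ splits $W$, and that $\lambda>1$ obeys $\lambda\vartheta<\pi$ on $Z$. For every $\delta>0$ there is a strict one-ended domain of width within $\delta$ of $\lambda\ell$ and of mass at most $\lambda m(W)+\delta$. It agrees with $W$ near the other edges, and any union of those edges that split $W$ still splits it.}

\bigskip
\noindent{\bf Proof.} Take the leaves of type (C). Choose $I\subset(0,\ell)$, of nearly full measure, on which $|\mu_t|$ and $\|\alpha_t\|_{C^1(Z)}$ are bounded. By the Arzel\`a-Ascoli theorem, we can divide $I$ into finitely many measurable sets $I_j$ on which $\mu_t$ and $\alpha_t\in C^0(Z)$ have arbitrarily small oscillation. Pick $t_j\in I_j$ and put $T_j=(\lambda-1)|I_j|$. By (\ref{C}), up to arbitrarily small errors,
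$$\sum T_j=(\lambda-1)\ell\ ,\quad\sum T_j\mu_{t_j}\le(\lambda-1)m(W)\ ,\quad\sum T_j\alpha_{t_j}\le(\lambda-1)\vartheta\ .$$
Insert a collar of length $T_j$ along each $\Sigma_{t_j}$. In polar coordinates about $Z$ these leaves are disjoint, so the insertions do not interfere. The width and mass are as required, and the new angle at $Z$ is less than $\pi$.

It remains to remove the singularity along $Z$. The new metric is smooth in polar coordinates. Its rescalings about a point of $Z$ converge, smoothly away from $Z$, to the product of ${\mathbb R}^5$ with a flat sector of angle less than $\pi$. Cut off the vertex of each sector by an arc that is strictly convex for the remaining region, transverse to both sides, and depends smoothly on the point of $Z$.

Transplanted at a small scale $r$, these arcs form a face with $H\ge c/r-O(1)>0$. It meets the old faces at angles in $(0,\pi)$, in the region where they have $H>0$. The truncated manifold is the required domain. \qed
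\bigskip

For the next two results, fix a leaf $\Sigma=\Sigma_t$ of type (B), with Jacobi field $A$ and with neck $Y$ of area $a=a_t$. Lemma 5.1 lets us attach the half-infinite collar $\Sigma\times[0,\infty)$ to $W_t$. The barriers and asymptotic estimates of section 4 apply in this collar.

A graph $\tau=f$ in the collar has upward mean curvature
\begin{equation}
H=-\frac{\dv_\Sigma X}{\rho A}\ ,\qquad X=\frac{\rho A^2\nabla f}{\sqrt{1+A^2|\nabla f|^2}}\ . \label{X}
\end{equation}
Suppose that on an end $f\in\cO(e^{-(\kappa+1)s})$ and $H=0$. Then $-X$ has a constant outward flux $J=-e^{4s}\bar f'+o(1)$, so $e^{4s}\bar f\to J/4$. By (\ref{mW}),
\begin{equation}
\mbox{moving a face from $\tau=0$ to $\tau=f$ adds $2J$ to the mass.} \label{cost}
\end{equation}

\noindent{\bf Proposition 5.3 (Creasing).} {\sl Let $a>0$, $0<\sigma'<\sigma<1$ and $\delta>0$. For large $n$ there is a strict one-ended domain of width within $\delta$ of $t$, and of mass at most $m(W_t)+2\sigma a+\delta$, which is split by each of $n$ disjoint unions of edges, all with interior angle at most $\pi-\sigma'/n$.}

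\bigskip
\noindent{\bf Proof.} Let $r$ be the signed distance to $Y$ in $\Sigma$. Fix $\sigma''\in(\sigma',\sigma)$ and a small $r_1>0$, and put $j_0=\sigma''/(2r_1)$. Choose a smooth function $j(r)\ge0$, supported in $|r|<2r_1$, with $\int j\,dr=\sigma$ and $j>j_0$ on $[-r_1,r_1]$. If $r_1$ is small, then $\int_\Sigma j\rho A\le\sigma a+\delta/4$.

Let $D\subset\Sigma$ be bounded. Adding $D$ to one side of $Y$, and then to the other, and using that $Y$ minimizes, we find $2\int_{Y\cap D}\rho A\le\int_{\partial D}\rho A$. The nearby level sets of $r$ are images of $Y$ under diffeomorphisms close to the identity, so they obey this inequality without the factor $2$. By the coarea formula,
\begin{equation}
\int_\Sigma j\rho A\,|f|\le\sigma\int_\Sigma\rho A\,|\nabla f| \label{coercive}
\end{equation}
for compactly supported $f$.

Since $\sigma<1$, the functional $\int\rho\sqrt{1+A^2|\nabla f|^2}-\int j\rho Af$ has a minimizer $f\ge0$ among functions of bounded variation that vanish for $s\ge S$. Its subgraph minimizes the corresponding functional among all sets \cite{Giusti}. The boundary of the subgraph is therefore smooth, with $H=j$.

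The half-disc barriers give $f\le\min(1,Ce^{-2s})$ for $s\ge s_0$, uniformly in $S$. Comparing with $\min(f,1)$ and using (\ref{coercive}) bounds the area above $\tau=1$. The lower density estimate then bounds $\sup f$. Letting $S\to\infty$, we obtain a hypersurface $\Gamma$ with $H=j$. The normal component of $\partial_\tau$ is a nonnegative solution of the linearized equation. It cannot vanish identically on a component of bounded height, so it is positive. Thus $\Gamma$ is a smooth graph.

By (\ref{X}), the fluxes at its two ends add up to $\int j\rho A$. By (\ref{cost}), the domain consisting of $W_t$ and the part of the collar below $\Gamma$ has the required width and mass.

We now concentrate the mean curvature into edges. Let $B$ be a continuous function supported in $(-\frac12,\frac12)$ and smooth on each side of $0$, where $B''\le1$. We can choose it so that $B'(0^-)-B'(0^+)>\sigma'/\sigma''$. Divide $[-r_1,r_1]$ into $n$ intervals of length $d$, with midpoints $c_i$. Displace $\Gamma$ along its outward normal by
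$$\frac{j_0\,d^2}{|\nabla^\Gamma r|}\sum_{i=1}^nB\left(\frac{r-c_i}{d}\right)\ .$$
This function is $O(d)$ in $C^1$, with bounded second derivatives on each smooth piece. Since $0<|\nabla^\Gamma r|\le1$, the new faces over $|r|\le r_1$ have $H\ge j-j_0-O(d)>0$. Over each level set $r=c_i$ there are convex edges, with exterior angle
$$j_0d\,\left(B'(0^-)-B'(0^+)\right)(1+o(1))\ge\sigma'/n\ .$$
Each such level set separates the two ends of $\Gamma$, and so splits the domain. \qed
\bigskip

The last construction gives an estimate which is not sharp, but which requires no prior lower bound on the mass.

\bigskip
\noindent{\bf Proposition 5.4.} {\sl $m(W_t)\ge-4a_t$.}

\bigskip
\noindent{\bf Proof.} Attach the collar to $W_t$ and double across $\tau=T/2$. This gives two copies of $W_t$ joined by $\Sigma\times[0,T]$.

Let $\Sigma_\pm$ be the two sides of $Y$. The region $\Sigma_\pm\times[0,T]$ has minimal faces meeting at right angles. Within it, minimize the area of the boundary of a set $\Omega_\pm$ whose trace at infinity is $\{0<\tau<T\}$, as in section 4. We obtain disjoint smooth minimal hypersurfaces $U_\pm$. Each has two ends, asymptotic to $\tau=0$ and $\tau=T$.

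We estimate the flux $J$ at an end of $U=U_\pm$. Let $U'=U\cap\{1<\tau<T-1\}$. The barriers confine $U'$ to $\{s<s_0\}$, with $s_0$ independent of $T$. Compare $\Omega_\pm$ with its union with $\Sigma_\pm\times(1,T-1)$. This shows that the area of $U'$ is at most $aT+C$, with $C$ independent of $T$.

Now $J$ is the flux of the Killing field $\partial_\tau$ along the minimal hypersurface $U$, and it is the same through every level set of $\tau$ in $U'$. By the coarea formula,
$$(T-2)J=\int_{U'}\rho A^2|\nabla^U\tau|^2\le\int_{U'}\rho\le aT+C\ .$$

Remove $\Omega_+$ and $\Omega_-$ from the double. What remains is a two-ended domain $W'$ without edges. It is split by the empty set, with $U_\pm\subset\partial_\pm W'$. By (\ref{cost}), applied to the four ends of $U_\pm$,
$$m(W')\le2m(W_t)+8a+O(1/T)+O(\epsilon)\ .$$
Its leaves of type (C) have no boundary, so they have $\mu\ge0$ on each end by Proposition 3.1. Hence $m(W')\ge0$ by (\ref{C}). Let $T\to\infty$ and $\epsilon\to0$. \qed

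\section{The sharp lower bound}

\noindent{\bf Proposition 6.1.} {\sl Every strict one-ended domain $W$ of width $\ell$ obeys}
$$m(W)\ge-\left(\frac\pi2\right)^4\ell^{-3}\ .$$

\noindent{\bf Proof.} Let $C_*$ be the supremum of $-\ell^3m(W)$ over all such domains, of all widths. For a given $W$ write $e(t)=-m(W_t)$. By (\ref{push}), $e$ is nonincreasing.

We first show that $C_*$ is finite. Suppose that $e(\ell)>0$. By (\ref{push}) and Proposition 5.4, $de/dt\le-3(e/4)^{4/3}$ almost everywhere. So the positive nondecreasing function $e^{-1/3}$ has derivative at least $4^{-4/3}$ almost everywhere. Integrating over $(0,\ell)$ gives $C_*\le256$.

Next, take a leaf $\Sigma_t$ as in Proposition 4.1, with $e(t)>0$. Then $a_t>0$ by Proposition 5.4. Apply Proposition 5.3, and then apply Proposition 5.2 to the $n$ unions of edges in turn. Each time we may take $\lambda=\exp(\sigma'/\pi n)$, since $(1-x)\exp x<1$ for $x>0$. Letting the errors tend to zero and $\sigma'\to\sigma$, the definition of $C_*$ gives
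\begin{equation}
\exp(4\sigma/\pi)\,t^3\left(e(t)-2\sigma a_t\right)\le C_*\ ,\qquad0<\sigma<1\ . \label{boot}
\end{equation}

Suppose that $C_*>(\pi/2)^4$, which is equivalent to $(2C_*/\pi)^{4/3}>C_*$. Choose $\sigma$ small, and then $C_1\in(0,C_*)$ close to $C_*$, so that
$$Q:=\left(\frac{C_1-C_*\exp(-4\sigma/\pi)}{2\sigma}\right)^{4/3}>C_*\ .$$
By (\ref{boot}), $a_t^{4/3}\ge Qt^{-4}$ for almost every $t$ at which $t^3e(t)>C_1$.

Choose $W$ with $\ell^3e(\ell)>C_1$. Let $(t_0,\ell]$ be the largest interval of this form on which $t^3e(t)>C_1$. It is nonempty because $e$ is nonincreasing. For positive $t\in[t_0,\ell]$, (\ref{push}) gives $e(t)\ge e(\ell)+Q(t^{-3}-\ell^{-3})$. That is,
\begin{equation}
t^3e(t)\ge Q-\left(Q-\ell^3e(\ell)\right)(t/\ell)^3\ge\ell^3e(\ell)>C_1\ . \label{last}
\end{equation}
If $t_0>0$, then (\ref{last}) at $t_0$ and the monotonicity of $e$ let us enlarge the interval. So $t_0=0$. But then (\ref{last}) gives $t^3e(t)>C_*$ for small $t$. This is impossible, since $W_t$ is a strict one-ended domain of width $t$. \qed

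\bigskip
\noindent{\bf Proof of Theorem 1.1.} Apply case (A) of Proposition 4.1 to $N$, using one circle factor of $T^2$. By (\ref{A}), some leaf is a data set of level $1$ whose mass density is at most $\mu(N)$. The map to the other circle factor restricts to this leaf, so we can repeat the step. We obtain a connected data set $M$ of level $2$, with a single end $[s_0,\infty)\times S^1_\beta\times S^5$, such that $\mu(M)\le\mu(N)$.

Next we make $M$ strict. With $\psi=\rho^{3/4}$ we have $R_\rho=R-\frac83\psi^{-1}\Delta\psi$. Replacing $\psi$ by $(1+\delta v)\psi$ adds to $\cE$ the term
$$-\frac{8\delta}{3(1+\delta v)}\,{\cal L}v\ ,\qquad{\cal L}v:=\psi^{-2}\dv(\psi^2\nabla v)\ .$$
For $s\ge s_1$, with $s_1$ large, take $v=e^{-4s}-e^{-(\kappa+2)s}$. This is decreasing, and $-{\cal L}v$ is comparable to $e^{-(\kappa+2)s}$. On the rest of $M$, solve ${\cal L}v=-c$ with matching boundary values. For small $c>0$ the corner at $s=s_1$ is concave, and it can be smoothed keeping ${\cal L}v<0$. The new data are strict, and $\mu(M)$ changes by $O(\delta)$.

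Finally, minimize area in $M$ as in section 4, prescribing $\{0<\theta<\beta/2\}$ at infinity. The minimizer is smooth. The unbounded components of its two sides are strict one-ended domains of width $\beta/2$. The terms $\bar\varphi_\pm$ cancel in the sum of their masses, which is therefore $\beta\mu(M)$. By Proposition 6.1,
$$\beta\mu(M)\ge-2\left(\frac\pi2\right)^4\left(\frac2\beta\right)^3=-\frac{\pi^4}{\beta^3}\ .$$
Letting $\delta\to0$ proves (\ref{main}). \qed

\section{Casimir energy and free energy}

\noindent This section is heuristic and is not used above. Horowitz and Myers \cite{HM} observed that the soliton and the black three-brane are two continuations of one Euclidean solution. The energy density of the first therefore equals the free energy density of the second at temperature $1/\beta$.

Our proof turns this equality into an inequality. The bound $3a^{4/3}$ of Proposition 3.1 is the energy density of a black brane with horizon area density $a$, and in the same units its entropy density is $4\pi a$. Suppose that we shorten a domain of width $\beta/2$ by a small length $\Delta$. To stretch it back we need creases of total angle $2\pi\Delta/\beta$, and these cost $4\pi a\Delta/\beta$. If the domain has least mass, the round trip cannot lower its mass. To first order in $\Delta$, this says that
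$$\mu\ge3a^{4/3}-\frac{4\pi a}{\beta}\ge-\left(\frac\pi\beta\right)^4\ .$$
The middle expression is energy minus temperature times entropy. It is least at $a=(\pi/\beta)^3$, the black brane of temperature $1/\beta$.

\appendix
\section{Almost every leaf is smooth}

\noindent In case (A) the ambient dimension is nine or eight. We absorb the weight into the metric by a conformal change, and use the following result, which builds on \cite{CMS}.

\bigskip
\noindent{\bf Theorem A.1 (\cite{CMSW}, Corollary 1.6).} {\sl Consider a family of area-minimizing boundaries with pairwise disjoint supports in a Riemannian manifold of dimension at most $11$, whose singular points lie in a compact set. Let $\mathfrak T$ be a Lipschitz function on the union of the supports that is constant on each. Then for almost every $t$, every member on which $\mathfrak T=t$ is smooth.}
\bigskip

The leaves $\Sigma_t$ are pairwise disjoint by the strict maximum principle \cite{Simon}, and they are smooth for $s\ge s_0$. Let $t$ be a point of continuity of the family $\Omega_t$. In a neighbourhood of $\Sigma_t\cap\{s\le s_0\}$, each nearby leaf is the whole of the corresponding minimizing boundary. We claim that there is a $c=c(t)>0$ such that
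\begin{equation}
{\rm dist}\left(\Sigma_t\cap\{s\le s_0+1\},\,\Sigma_{t'}\right)\ge c\,|t-t'|\qquad\mbox{for }|t-t'|<c\ . \label{sep}
\end{equation}
Given this, divide the parameters into countably many sets of small diameter on which $c$ is bounded below. Theorem A.1 applies to each, with $\mathfrak T=t$.

On the end, the difference quotient of $t+\varphi_t$ is positive and tends to $1$. The barrier estimate of section 4 and the Harnack inequality bound it below at $x_0$. The regular part of $\Sigma_t$ is connected \cite{Ilmanen}, so the Harnack inequality gives (\ref{sep}) on each of its compact subsets. Near the singular set $\cal S$ we use a two-point argument in the manner of \cite{Ilmanen}.

In ${\mathbb R}^8$ and ${\mathbb R}^9$, the Hessian of $-r^3(r^2+|x|^2)^{-1/2}$ has positive trace on every hyperplane. On $|x|\le r$ this trace is bounded below independently of $r$. Transplant the function by normal coordinates and cut it off at a small fixed radius, which causes an error $O(r^3)$. Since $\cal S$ is compact and has Hausdorff dimension at most $1$, it is covered by finitely many balls with $\sum r_i^3$ as small as we like. Summing and rescaling, we obtain for any $C$ a smooth function $v$ and a neighbourhood $\cal U$ of $\cal S$, such that $\Delta_{\Sigma_t}v>C$ at regular points in $\cal U$.

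Minimize $\log d(x,x')-v(x)$ over $x\in\Sigma_t\cap\overline{\cal U}$ and $x'\in\Sigma_{t'}$, with $t'$ near $t$. At the minimum $d=d(x,x')$ is small. Suppose that $x\in{\cal U}$. Near $x$ and $x'$, each leaf lies on one side of a smooth hypersurface through that point, so both points are regular.

The segment from $x$ to $x'$ is normal to $\Sigma_{t'}$, and it makes some angle $\gamma\in[0,\pi/2]$ with the normal of $\Sigma_t$. Choose orthonormal bases of the two tangent planes that agree under parallel transport, except for one pair of vectors at angle $\gamma$. Sum the second variations of $\log d$ over these pairs of directions. The mean curvatures vanish, so
$$\Delta_{\Sigma_t}v(x)\le\frac{(1-\cos\gamma)^2-\sin^2\gamma}{d^2}+C_0\le C_0\ ,$$
where $C_0$ depends only on the ambient curvature. If $C\ge C_0$, this is a contradiction.

The minimum is therefore attained on $\Sigma_t\cap\partial{\cal U}$, which is a compact subset of the regular part. This proves (\ref{sep}).

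\begin{thebibliography}{99}
\bibitem{BW} T Balehowsky and E Woolgar, {\it The Ricci flow of asymptotically hyperbolic mass and applications}, J Math Phys 53 (2012) 072501.
\bibitem{BCHMN} H Barzegar, PT Chru\'sciel, M H\"orzinger, M Maliborski and L Nguyen, {\it Remarks on the energy of asymptotically Horowitz-Myers metrics}, Phys Rev D 101 (2020) 024007.
\bibitem{BL} HL Bray and DA Lee, {\it On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math J 148 (2009) 81--106.
\bibitem{BH1} S Brendle and P-K Hung, {\it Systolic inequalities and the Horowitz-Myers conjecture}, arXiv:2406.04283.
\bibitem{BH2} S Brendle and P-K Hung, {\it The rigidity statement in the Horowitz-Myers conjecture}, arXiv:2504.16812.
\bibitem{CMS} O Chodosh, C Mantoulidis and F Schulze, {\it Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.
\bibitem{CMSW} O Chodosh, C Mantoulidis, F Schulze and Z Wang, {\it Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.
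\bibitem{CH} PT Chru\'sciel and M Herzlich, {\it The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J Math 212 (2003) 231--264.
\bibitem{CM} NR Constable and RC Myers, {\it Spin-two glueballs, positive energy theorems and the AdS/CFT correspondence}, arXiv:hep-th/9908175.
\bibitem{GSW} GJ Galloway, S Surya and E Woolgar, {\it On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton}, Commun Math Phys 241 (2003) 1--25.
\bibitem{Giusti} E Giusti, {\it Minimal surfaces and functions of bounded variation} (Birkh\"auser, 1984).
\bibitem{GL} M Gromov and HB Lawson, {\it Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ Math IH\'ES 58 (1983) 83--196.
\bibitem{HS} R Hardt and L Simon, {\it Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann of Math 110 (1979) 439--486.
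\bibitem{HM} GT Horowitz and RC Myers, {\it The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys Rev D 59 (1998) 026005.
\bibitem{Ilmanen} T Ilmanen, {\it A strong maximum principle for singular minimal hypersurfaces}, Calc Var PDE 4 (1996) 443--467.
\bibitem{KWY} M Khuri, G Weinstein and S Yamada, {\it Proof of the Riemannian Penrose inequality with charge for multiple black holes}, J Diff Geom 106 (2017) 451--498.
\bibitem{KP} Y Kiem and D Park, {\it A non-perturbative evidence toward the positive energy conjecture for asymptotically locally $AdS_5$ IIB supergravity on $S^5$}, arXiv:hep-th/9809174.
\bibitem{MS} M Mars and W Simon, {\it On uniqueness of static Einstein-Maxwell-dilaton black holes}, Adv Theor Math Phys 6 (2002) 279--305.
\bibitem{Schoen} R Schoen, {\it Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math 1365 (Springer, 1989) 120--154.
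\bibitem{SY} R Schoen and S-T Yau, {\it On the structure of manifolds with positive scalar curvature}, Manuscripta Math 28 (1979) 159--183.
\bibitem{Simon} L Simon, {\it A strict maximum principle for area minimizing hypersurfaces}, J Diff Geom 26 (1987) 327--335.
\bibitem{SW} B Solomon and B White, {\it A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ Math J 38 (1989) 683--691.
\end{thebibliography}

\end{document}
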